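# Almost convexity in soluble groups: a general obstruction, and polycyclic examples of exponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Warshall proved that a large class of abelian-by-cyclic groups is not almost convex for any generating set. We extend this to every finitely generated group that virtually has an abelian normal subgroup with two opposite weights. We then show that such a theorem cannot hold for all soluble groups of exponential growth: we construct almost convex generating sets for many of them, including $\mathbb Z[1/6]\rtimes\mathbb Z^2$ and a polycyclic group $\mathbb Z^6\rtimes\mathbb Z^2$. For affine groups of rings of $S$-integers in a global field with at most one archimedean place, the two results give a complete classification.

## 1. Introduction

Generating sets are finite and symmetric. We write $|g|$ for word length and $B(r)$ for the closed ball about $1$ in the Cayley graph. Following Cannon [C], a group is *almost convex* for a generating set if for every $k$ there is $N$ such that any two vertices of any $B(r)$ at distance at most $k$ are joined in $B(r)$ by a path of length at most $N$.

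### Previous results

The following groups are not almost convex for any generating set:

- cocompact lattices in Sol (Cannon, Floyd, Grayson and Thurston [CFGT]);
- the groups $BS(1,n)$ with $|n|>1$ (Miller and Shapiro [MS]);
- the groups $M\rtimes\mathbb Z$, where the module $M\neq0$ has a finite strongly $t$-logarithmic $t$-generating set (Warshall [W1]; the sequel [W2] recasts the method in terms of pairs of valuations);
- the groups $\mathbb Z^N\rtimes_T\mathbb Z$, where $T\in SL_N(\mathbb Z)$ has an eigenvalue off the unit circle (Bregman [Bg]).

All these groups are virtually abelian-by-cyclic. Elder and Hermiller [EH] give quantitative results for Baumslag–Solitar groups. On the positive side, virtually abelian groups and lattices in Nil have almost convex generating sets [C, SS]. To my knowledge, no almost convex soluble group of exponential growth was known.

### New results

An *affine representation* of a group $H$ is an action $\rho(h)z=\alpha(h)z+\tau(h)$ on a field equipped with an absolute value. Its *weight* is the homomorphism $\log|\alpha|\colon H\to\mathbb R$.

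**Theorem A.** *Let $G$ be finitely generated, $H\le G$ of finite index, and $A$ an abelian normal subgroup of $H$. Suppose $H$ has affine representations $\rho_+,\rho_-$ whose weights are nonzero and are negative multiples of each other, and that each $\rho_\pm(A)$ contains a nontrivial translation. Then $G$ is not almost convex for any generating set.*

*More precisely, for each generating set there are $k$, $\varepsilon>0$ and arbitrarily large $r$ such that two vertices of $B(r)$ at distance at most $k$ are joined by no path in $B(r)$ of length at most $\varepsilon r$.*

Nothing is assumed about $H/A$.

**Corollary B.** *Let $G$ be finitely generated. Suppose some metabelian subgroup of finite index has an abelian-by-cyclic quotient that is not virtually nilpotent. Then, for every finitely generated group $L$, the group $G\times L$ is not almost convex for any generating set. In particular, an almost convex virtually abelian-by-cyclic group is virtually nilpotent.*

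This contains all four results listed above. The main theorem goes in the opposite direction. Let $K$ be a global field, $\Sigma$ a finite set of places containing the archimedean ones, $\mathcal O$ the ring of $\Sigma$-integers, and $Q\le\mathcal O^\times$ a subgroup of finite index. Put $\Gamma=\mathcal O\rtimes Q$.

**Theorem C.** *Suppose that $|\Sigma|\ge3$ and that one of the following holds:*

- **(I)** *$\log|Q|_i$ is a discrete subgroup of $\mathbb R$ for every $i\in\Sigma$;*
- **(II)** *$K$ is a number field and $\Sigma$ contains at least two finite places.*

*Then $\Gamma$ is almost convex for some generating set.*

**Corollary D.**

1. *There is an almost convex torsion-free polycyclic group $\mathbb Z^6\rtimes\mathbb Z^2$ of exponential growth.*
2. *Let $K$ be $\mathbb Q$, an imaginary quadratic field or a global function field, and let $|\Sigma|\ge2$. Then $\Gamma$ is almost convex for some generating set if and only if $|\Sigma|\ge3$.*
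3. *Baumslag's group $\mathbb Z[x^{\pm1},(1+x)^{-1}]\rtimes\langle x,1+x\rangle$ is not almost convex for any generating set. Its reduction modulo any prime is almost convex for some generating set.*

The word "some" in Theorem C cannot be replaced by "every" (Proposition 2). Theorem C does not cover lattices $\mathbb Z^3\rtimes\mathbb Z^2$ arising from totally real cubic fields, and I do not know whether they can be almost convex. The results of [W1] on dead-end depth are not addressed here.

**Sources of ideas.** The test elements in Theorem A, and the use of two opposed valuations, come from [CFGT, MS, W1, W2]. Section 4 describes word length by paths that visit half-spaces, as Levitin [L] does for Riemannian distances on Sol-type Lie groups. The norm used in case (I) was suggested by the simplex–permutohedron billiard of [Ba, ORS]. The relation between almost convexity and connected horoballs is discussed in [S].

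## 2. Paths in the line

For a real number $a$, put $a^\pm=\max(\pm a,0)$. For $\Delta\ge0$, put $\operatorname{lg}\Delta=1+\log(1+\Delta)$. We often use that $\varepsilon\Delta-C\operatorname{lg}\Delta$ is bounded below when $\varepsilon>0$.

**Lemma 1.** *Let $\xi\colon[0,L]\to\mathbb R$ be piecewise linear, with $\xi(0)=0$ and image $[-c^-,c^+]$. Define its defect by*
$$\delta=\int|\xi'|-\bigl(2c^++2c^--|\xi(L)|\bigr).$$
*Then $\delta\ge0$, and for $\kappa>0$,*
$$\int e^{\pm\kappa\xi}|\xi'|\le(\delta+2/\kappa)\,e^{\kappa c^\pm}.$$

*Proof.* Let $\nu(\lambda)$ be the number of times $\xi$ takes the value $\lambda\in[-c^-,c^+]$. Let $\nu_0(\lambda)$ be $1$ if $\lambda$ lies between $0$ and $\xi(L)$, and $2$ otherwise. Then $\nu\ge\nu_0$ almost everywhere, and $\delta=\int(\nu-\nu_0)$. Hence
$$\int e^{\kappa\xi}|\xi'|=\int\nu(\lambda)e^{\kappa\lambda}\,d\lambda\le\delta e^{\kappa c^+}+2\int_{-\infty}^{c^+}e^{\kappa\lambda}\,d\lambda .$$
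For the other sign, replace $\xi$ by $-\xi$. ∎

## 3. The obstruction

### Proof of Theorem A

Fix a generating set $S$. Write $|\alpha_\pm|=e^{\pm\kappa_\pm\chi}$, where $\chi\colon H\to\mathbb R$ is nonzero and $\kappa_\pm>0$.

**Step 1: a height function.** Choose right coset representatives for $H$, including $1$. Write $g=\pi(g)r(g)$ with $\pi(g)\in H$ and $r(g)$ a representative. In the Schreier graph, give the edge from $r$ to $r(rs)$ the value $\chi(\pi(rs))$. Reversing an edge negates its value.

Closed walks at $1$ realise all values in $\chi(H)$. So the maximum of value divided by length, over simple directed cycles, is positive. Rescale $\chi$, and correspondingly $\kappa_\pm$, so that this maximum is $1$.

Let $D(r)$ be the minimum of length minus value over walks from $1$ to $r$. It exists because no cycle contributes negatively, and $D(1)=0$. Put $\xi(g)=\chi(\pi(g))+D(r(g))$. Then $\xi$ extends $\chi$ and changes by at most $1$ along each edge of the Cayley graph.

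Take a maximising cycle, of length $p$, based at $r$ and labelled $w$. The element $t=rwr^{-1}\in H$ satisfies
$$\chi(t)=p,\qquad |t^m|\le p|m|+O(1).$$

**Step 2: a lower bound for word length.** Put $\tau_\pm(g)=\tau_\pm(\pi(g))$ and $a_\pm(g)=\kappa_\pm^{-1}\log|\tau_\pm(g)|$. The identity $\tau(hh')=\tau(h)+\alpha(h)\tau(h')$ gives, for every edge path $g_0,\dots,g_n$,
$$|\tau_\pm(g_n)-\tau_\pm(g_0)|\le C\sum_{s<n}e^{\pm\kappa_\pm\xi(g_s)}.\tag{1}$$

Take a geodesic from $1$ to $g$, interpolate $\xi$ linearly along it, and apply Lemma 1. Put
$$\Delta=|g|-\bigl(2c^++2c^--|\xi(g)|\bigr)=\delta+\int(1-|\xi'|).$$
Then $\int e^{\pm\kappa_\pm\xi}\le(\Delta+2/\kappa_\pm)e^{\kappa_\pm c^\pm}$. By (1), $a_\pm(g)\le c^\pm+O(\operatorname{lg}\Delta)$. Therefore, for a constant $C_0$,
$$|g|\ge2a_+(g)+2a_-(g)-|\xi(g)|-C_0.\tag{2}$$

**Step 3: the test elements.** An affine map commuting with a nontrivial translation is a translation. So $A$ acts by translations in both representations, and $\chi(A)=0$. Choose $u_\pm\in A$ with $\tau_\pm(u_\pm)\ne0$, and put
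$$g_m=(t^mu_+t^{-m})(t^{-m}u_-t^m).$$
Then $a_\pm(g_m)=pm+O(1)$ as $m\to\infty$. The two factors commute, so for $0<j\le m$,
$$g_mt^{-j}=t^mu_+t^{-2m}u_-t^{m-j},\qquad g_mt^{j}=t^{-m}u_-t^{2m}u_+t^{j-m}.$$
Both elements lie in $B(r_m)$, where $r_m=4pm-pj+C_1$ and the integer $C_1$ is independent of $j$ and $m$. Their distance is $k=|t^{2j}|$.

Fix $j$, and suppose a path of length at most $m/2$ joins them. Their heights have opposite signs, so the path contains a vertex $g$ with $|\xi(g)|\le1$. This vertex is within $m/2+|t^j|$ of $g_m$, and $\xi(g_m)=0$. By (1),
$$|\tau_\pm(g)-\tau_\pm(g_m)|=O_j(e^{\kappa_\pm m/2}).$$
For large $m$ it follows that $a_\pm(g)\ge pm-C_2$, with $C_2$ independent of $j$. By (2), $|g|\ge4pm-4C_2-1-C_0$.

If $j$ was chosen with $pj>C_0+C_1+4C_2+1$, then $|g|>r_m$, so the path leaves the ball. ∎

### Proof of Corollary B

We use the following theorem of Groves, in the form proved in [Br, §4.2]. *A finitely generated metabelian group that is not virtually nilpotent has a homomorphism to the affine group of a field whose image is not virtually nilpotent.* The field may be taken finitely generated. The derived subgroup of the image is a nontrivial group of translations, and the group of linear parts is infinite.

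Also, if a nonzero element $\alpha$ of a finitely generated field is not a root of unity, there are absolute values with $|\alpha|_+>1>|\alpha|_-$. On the subfield generated by $\alpha$, this is clear when $\alpha$ is transcendental, and otherwise follows from Kronecker's theorem and the product formula. These absolute values extend to the whole field.

Let $H$ be the given metabelian subgroup, and apply Groves's theorem to its abelian-by-cyclic quotient. The abelian normal subgroup of that quotient contains the derived subgroup, so it acts by translations. The linear parts therefore form an infinite cyclic group $\langle\alpha\rangle$. The absolute values $|\cdot|_\pm$ give opposite weights, and Theorem A applies to $H\times L$ with $A=[H,H]$. ∎

To recover Warshall's theorem, suppose $M\ne0$ and $M\rtimes\langle t\rangle$ is finitely generated and virtually nilpotent. Then some $t^m$, $m>0$, fixes a nonzero $v\in M$. Shifting a shortest $t$-word for $v$ by powers of $t^m$ gives further shortest $t$-words for $v$. This contradicts $t$-efficiency, which follows from Warshall's hypothesis by [W1, Proposition 2.1].

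**Proposition 2.** *A finitely generated metabelian group $G$ that is not virtually nilpotent has a generating set for which it is not almost convex.*

*Proof.* The two facts above give an element $t$ and affine representations with $|\alpha_\pm|=e^{\pm\kappa_\pm\xi_\pm}$, where $\kappa_\pm>0$ and $\xi_\pm(t)=1$. In both, $A=[G,G]$ acts by translations, not all trivial. Fix a generating set $S_0$. After replacing $t$ by a power and renormalising, we have $|\xi_\pm|\le1/8$ on $S_0$. Let $S=S_0\cup\{t^{\pm1}\}$.

Repeat Step 2, with $\xi$ the exponent sum of the letter $t$ in the prefixes of a geodesic word. At most $\Delta$ letters lie in $S_0$, so $|\xi_\pm-\xi|\le\Delta/8$ on all prefixes. Hence $a_\pm(g)\le c^\pm+\Delta/8+O(\operatorname{lg}\Delta)$, and
$$|g|\ge2a_+(g)+2a_-(g)-|\xi_+(g)|+3\Delta/8-O(\operatorname{lg}\Delta).$$
Thus (2) holds with $\xi_+$ in place of $\xi$, while (1) holds with $\xi_\pm$. Step 3 now applies with $p=1$. ∎

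## 4. Word length in $\Gamma$ up to an additive constant

From now on assume the hypotheses of Theorem C. Put $d=|\Sigma|$, $E=\prod_{i\in\Sigma}K_i$ and $V=Q\otimes\mathbb R$. Write $\bar q$ for the image of $q$ in $V$. At archimedean places, $|\cdot|_i$ is the usual absolute value on $\mathbb R$ or $\mathbb C$. We use two standard facts.

- The ring $\mathcal O$ is discrete and cocompact in $E$. Fix a compact set $\Omega\ni0$ with $\mathcal O+\Omega=E$.
- By the unit theorem, $Q$ is finitely generated and $\dim V=d-1$. The functionals $\lambda_i$ given by $\lambda_i(\bar q)=\log|q|_i$ span $V^*$. Up to scale, their only linear relation is the product formula, whose coefficients are positive.

We will choose constants $\kappa_i>0$ and a norm on $V$. Put $\ell_i=\kappa_i^{-1}\log|\cdot|_i$ on $K_i$, with $\ell_i(0)=-\infty$, and put $\chi_i=\lambda_i/\kappa_i$.

### 4.1. The norm

**Case (I).** Each $\lambda_i$ is a multiple of a rational functional. By uniqueness of the relation, we can choose the $\kappa_i$ so that the $\chi_i$ are rational and sum to zero. Use the coordinates $h_i=\chi_i(h)/d$ to identify $V$ with $\mathbb R^d/\mathbb R(1,\dots,1)$, and let $e_i$ be the images of the standard basis vectors. Then
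$$\chi_i(h)=\sum_j(h_i-h_j),\qquad\text{and we set}\qquad\|h\|=\sum_{i<j}|h_i-h_j|.$$

**Case (II).** Number the finite places $j=1,\dots,k$, where $k\ge2$. In this case $i$ will usually denote an archimedean place.

For each $j$, the common kernel of the other finite $\lambda_{j'}$ is a rational subspace, on which the archimedean $\lambda_i$ are coordinates. Choose a rational vector $f_j$ in it, with all archimedean $\lambda_i(f_j)$ close to $-1$ if $j=1$, and close to $-3/4$ if $j>1$. The product formula gives $\lambda_j(f_j)>0$. Normalise so that $\chi_j(f_j)=1$ and $\chi_i(f_1)=-1$.

Let $W$ be the common kernel of all the finite $\chi_j$. Choose a rational basis of $W$ on which all $|\chi_i|\le1/20$. Together with the $f_j$ it forms a basis of $V$, and we use the corresponding $\ell^1$ norm. Writing $h=(y,x)=\sum y_jf_j+x$ with $x\in W$, we have
$$\chi_j(h)=y_j,\qquad\chi_i(h)=-\sum_jw_{ij}y_j+\chi_i(x),$$
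where
$$w_{i1}=1,\qquad 2/3\le w_{ij}\le1,\qquad|\chi_i(x)|\le\|x\|/20.$$

In both cases the unit ball is a rational polytope. Divide the norm, the coordinates and all the $\ell_i$ by the same large, sufficiently divisible integer. The formulas above are preserved, and we may now assume that:

- the vertices of the unit ball lie in $\bar Q$;
- the finite set $T=\{q:\|\bar q\|\le1\}$ generates $Q$;
- every $\kappa_i\ge20$.

### 4.2. Words and paths

Paths in $V$ are polygonal. For a path $\gamma$ and a finite place $i$, put $R_i(\gamma)=\max_\gamma\chi_i$. For an archimedean place, put
$$R_i(\gamma)=\kappa_i^{-1}\log\Bigl(\max_\gamma e^{\kappa_i\chi_i}+\int_\gamma e^{\kappa_i\chi_i}\,ds\Bigr),$$
where $ds$ is arc length.

**Lemma 3.** *There is a generating set $S$ of $\Gamma$ with the following properties.*

- **(a)** *If $\gamma$ runs from $0$ to $\bar q$ and $R_i(\gamma)\ge\ell_i(v)$ for all $i\in\Sigma$, then $|(v,q)|\le\operatorname{len}\gamma+O(1)$.*
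- **(b)** *For each $(v,q)$ there is a path $\gamma$ from $0$ to $\bar q$ such that $\Delta=|(v,q)|-\operatorname{len}\gamma\ge0$ and $\ell_i(v)\le R_i(\gamma)+O(\operatorname{lg}\Delta)$ for all $i\in\Sigma$.*

*Proof.* (a) Parametrise $\gamma$ by arc length. Write $\gamma'=\sum_uc_uu$, a piecewise constant convex combination of the vertices $u$ of the unit ball. The point $\sum_u\lfloor\int_0^tc_u\rfloor u$ stays at bounded distance from $\gamma(t)$. It makes at most $\operatorname{len}\gamma$ steps, and waits a bounded time between steps.

Lift this walk to $Q$ and append boundedly many steps, the last one trivial. We obtain $1=q_0,\dots,q_n=q$ with steps in $T$ and $n\le\operatorname{len}\gamma+O(1)$. By hypothesis,
$$|v|_i\le C\max_{s<n}|q_s|_i\quad(i\text{ finite}),\qquad|v|_i\le C\sum_{s<n}|q_s|_i\quad(i\text{ archimedean}).$$
Hence $v=\sum_{s<n}q_s\epsilon_s$ in $E$, with all $\epsilon_s$ in a fixed compact set. At a finite place use one maximising term, and at an archimedean place divide $v$ in proportion to the numbers $|q_s|_i$.

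Choose $v_s\in\mathcal O$ with $\sum_{s'<s}q_{s'}\epsilon_{s'}-v_s\in q_s\Omega$, taking $v_0=0$ and $v_n=v$. The elements $q_s^{-1}(v_{s+1}-v_s)$ lie in $\mathcal O$ and in a fixed compact set, so they lie in a fixed finite set $D$. Let $S$ consist of the nontrivial elements of $D\times T$ and their inverses. Then the $(v_s,q_s)$ trace a path of length at most $n$ from $1$ to $(v,q)$. Every $(v,q)$ admits some $\gamma$ as in (a), so $S$ generates.

(b) Let $(v_s,q_s)$ be the vertices of a geodesic, and let $\gamma$ be the polygon through the $\bar q_s$. Its sides have length at most $1$. We have $v=\sum q_s\epsilon_s$ with the $\epsilon_s$ in a fixed finite set. At finite places, use the ultrametric inequality. At archimedean places, use
$$\sum_s|q_s|_i\le\Delta\max_\gamma e^{\kappa_i\chi_i}+C\int_\gamma e^{\kappa_i\chi_i}\,ds.\qquad∎$$

We use this generating set for the rest of the paper.

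### 4.3. The formula

Let $a\in[-\infty,\infty)^\Sigma$. In case (I), put $\mu_i(h)=\sum_j(h_i-h_j)^+$, so that $\sum_i\mu_i(h)=\|h\|$. Define
$$F(a,h)=\sum_i\max\bigl(\mu_i(h),\,2a_i-\mu_i(h)\bigr).\tag{3}$$
In case (II), define
$$F(a,h)=\|x\|+\sum_{j=1}^k\bigl(2\max(a_j,y_j,0)-y_j\bigr)+2\Theta^+,\tag{4}$$
where
$$\Theta=\inf_\eta\ \max_{i\text{ arch.}}\Bigl(a_i-\sum_jw_{ij}y_j^--R_i(\eta)\Bigr)$$
and $\eta$ ranges over geodesics in $W$ from $0$ to $x$.

**Lemma 4.** *In case (II), let $\eta$ be a path in $W$ from $0$ to $x$, of length $\|x\|+\delta$. There is a geodesic $\tilde\eta$ with the same endpoints such that $R_i(\eta)\le R_i(\tilde\eta)+\delta/10$ for all archimedean $i$. Consequently $2\Theta^+$ is $\frac25$-Lipschitz in $x$.*

*Proof.* Replace each coordinate $\xi(t)$ of $\eta$ with final value $c\ge0$ by $\min(c,\max_{t'\le t}\xi(t'))$. Treat negative final values symmetrically. The resulting path $\tilde\eta$ has monotone coordinates, so it is a geodesic. It stays within $\delta$ of $\eta$ at each time, and its speed never exceeds that of $\eta$. The difference of the speeds integrates to $\delta$. Thus
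$$e^{\kappa_iR_i(\eta)}\le e^{\kappa_i\delta/20}(1+\delta)\,e^{\kappa_iR_i(\tilde\eta)}.$$
Since $\kappa_i\ge20$, the first claim follows.

For the second, extend a geodesic ending at $x$ by the segment to $x'$. No $R_i$ decreases, and the first claim applies with $\delta\le2\|x-x'\|$. ∎

In both cases, then, $F$ is Lipschitz in $h$, uniformly in $a$. It is nondecreasing in $a$, and increasing all $a_i$ by $c$ increases it by at most $2dc$.

**Proposition 5.** *Uniformly on $\Gamma$, we have $|(v,q)|=F\bigl((\ell_i(v))_i,\bar q\bigr)+O(1)$.*

*Proof.* By Lemma 3 and the properties just listed, it suffices to prove two statements about paths from $0$ to $h$.

- *Upper bound.* For every $a$, some path has all $R_i\ge a_i$ and length at most $F(a,h)+1$.
- *Lower bound.* Every path $\gamma$ satisfies $F((R_i(\gamma))_i,h)\le\operatorname{len}\gamma+O(1)$.

*Case (I), upper bound.* Put $P_i=(\min(h_j,h_i))_j\in V$. Visit these points in order of increasing $h_i$. This path runs from $0$ to $h$. Each coordinate difference is monotone along it, so its length is $\|h\|$.

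We have $\chi_i(P_i)=\mu_i(h)$ and $\chi_i(e_i)=\|e_i\|$. At each $P_i$, insert an excursion that travels a distance $(a_i-\mu_i(h))^+$ in direction $e_i$ and returns. The total length is $F(a,h)$.

*Case (I), lower bound.* Let $c_{ij}=\max(\gamma_i-\gamma_j)$ and $A_i=\sum_jc_{ij}$, so that $A_i\ge\mu_i(h)$. Let $\Delta$ be the sum of the defects of the functions $\gamma_i-\gamma_j$ for $i<j$. Then
$$\operatorname{len}\gamma=\Delta+2\sum_iA_i-\|h\|=\Delta+F((A_i)_i,h).$$
For every $j$ we have $\chi_i(\gamma)\le A_i+(\gamma_i-\gamma_j-c_{ij})\le A_i$. Also $\|\gamma'\|\le d\sum_j|\gamma_i'-\gamma_j'|$. Lemma 1 therefore gives $R_i(\gamma)\le A_i+O(\operatorname{lg}\Delta)$, and the bound follows.

*Case (II), upper bound.* Put $\theta=\Theta^++\frac12$, and choose $\eta$ for which the maximum defining $\Theta$ is at most $\theta$. Travel from $0$ to $-\sum y_j^-f_j-\theta f_1$, follow a translate of $\eta$, and go straight to $h$. This achieves $R_i\ge a_i$ at the archimedean places, with length at most $\|h\|+2\theta$.

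For each $j$, add an excursion that travels a distance $(a_j-y_j^+)^+$ in direction $f_j$ and returns. Put it at the start if $y_j\le0$, and at the end otherwise. The total length is at most $F(a,h)+1$.

*Case (II), lower bound.* Let the $j$-th coordinate of $\gamma$ have image $[-c_j^-,c_j^+]$ and defect $\delta_j$. Let the projection $\eta$ of $\gamma$ to $W$ have length $\|x\|+\delta_0$. With $\Delta=\delta_0+\sum_j\delta_j$,
$$\operatorname{len}\gamma=\Delta+\|x\|+\sum_j(2c_j^+-y_j)+2\sum_j(c_j^--y_j^-).$$
At finite places, $R_j(\gamma)=c_j^+$. At an archimedean place, split $ds$ into its $W$-part and its $k$ other parts, and apply Lemma 1 to each of the latter. This gives
$$R_i(\gamma)\le\sum_jw_{ij}c_j^-+R_i(\eta)+O(\operatorname{lg}\Delta).$$
By Lemma 4, for $a=(R_i(\gamma))_i$ we get
$$\Theta^+\le\sum_j(c_j^--y_j^-)+\Delta/10+O(\operatorname{lg}\Delta).$$
Hence $F(a,h)\le\operatorname{len}\gamma-4\Delta/5+O(\operatorname{lg}\Delta)$. ∎

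## 5. Reduction to connected horoballs

The group $\Gamma$ acts on $X=E\times V$ by $(v,q)(z,h)=(v+qz,\bar q+h)$. We map $\Gamma$ to $X$ by the orbit of $(0,0)$. Put $\Phi(z,h)=F((\ell_i(z_i))_i,h)$, so that $\Phi(g)=|g|+O(1)$ on $\Gamma$.

In both (3) and (4), replacing each $a_i$ by $\max(a_i,\chi_i(h))$ leaves $F$ unchanged. Also $\ell_i(z+z')\le\max(\ell_i(z),\ell_i(z'))+1$. So for $c\ge0$,
$$\ell_i(z_i-z_i')\le\chi_i(h)+c\ \text{ for all }i\quad\Longrightarrow\quad|\Phi(z,h)-\Phi(z',h)|\le2d(c+1).\tag{5}$$
In case (II), if $z$ and $z'$ differ only at archimedean places, the bound improves to $2(c+1)$.

Call $(z',h')$ *$c$-close* to $(z,h)$ if $\|h-h'\|\le c$ and the hypothesis of (5) holds. This relation is $\Gamma$-invariant, and it is symmetric and transitive up to a controlled change of $c$. It has three further properties.

- The values of $\Phi$ at $c$-close points differ by an amount bounded in terms of $c$.
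- There is $c_0$ such that every point of $X$ is $c_0$-close to an element of $\Gamma$, by cocompactness.
- Two $c$-close elements of $\Gamma$ are at word distance bounded in terms of $c$, by discreteness.

A *route* in $X$ is a finite sequence of moves of two kinds.

- A *slide* moves $h$, or one archimedean coordinate $z_i$, along a straight segment.
- A *jump* replaces one $z_i$ by some $z_i'$ with $\ell_i(z_i-z_i')\le\chi_i(h)$.

Take all limits in $n$ along a fixed nonprincipal ultrafilter. Given a sequence $g_n\in\Gamma$, define
$$b(p)=\lim\bigl(\Phi(g_np)-\Phi(g_n)\bigr),\qquad p\in X.$$
This function is finite. It is Lipschitz in $h$ and satisfies (5), including the improved bound.

**Proposition 6.** *The function $b$ is at bounded distance from a function $b_0$ such that, for every $M>0$, any two points of $\{b_0\le-M\}$ are joined by a route in that set.*

*Proof of Theorem C, assuming Proposition 6.* Suppose $(\Gamma,S)$ is not almost convex. After passing to a subsequence, there are $u\in\Gamma$ and $g_n\in\Gamma$ with $|g_nu|\le|g_n|$, such that no path of length at most $n$ joins $g_n$ to $g_nu$ in $B(|g_n|)$. Necessarily $|g_n|\to\infty$.

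Put $\beta(g)=\lim(|g_ng|-|g_n|)$. Then $\beta(1)=0$ and $\beta(u)\le0$. Every vertex has a neighbour at which $\beta$ is smaller by one. By Proposition 5, $\beta-b_0$ is bounded on $\Gamma$.

Consider a route in $\{b_0\le-M\}$ between two elements of $\Gamma$. Subdivide it so that consecutive points are $1$-close, and replace each interior point by a $c_0$-close element of $\Gamma$. Joining consecutive elements by geodesics gives an edge path in $\{\beta\le-M+C\}$, where $C\geq 0$ depends neither on $M$ nor on the route.

Take $M=C+1$. From each of $1$ and $u$, follow edges that decrease $\beta$ until $\{b_0\le-M\}$ is reached. Join the resulting points by Proposition 6. We obtain a finite edge path from $1$ to $u$ whose interior vertices satisfy $\beta\le-1$.

For arbitrarily large $n$, the translate of this path by $g_n$ joins $g_n$ to $g_nu$ inside $B(|g_n|)$. Its length does not depend on $n$, a contradiction. ∎

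## 6. Proof of Proposition 6

Write $g_n=(v_n,q_n)$, $h^n=\bar q_n$ and $\zeta^n=-q_n^{-1}v_n$. Let $\zeta_i$ be the limit of $\zeta^n$ in the one-point compactification $K_i\cup\{\infty\}$. We have
$$\ell_i(v_n+q_nz_i)=\chi_i(h^n)+\ell_i(z_i-\zeta^n).\tag{6}$$
If $\zeta_i=\infty$, then $\ell_i(z_i-\zeta^n)-\ell_i(\zeta^n)\to0$ for each $z_i$.

### Case (I)

Write $j\prec i$ if $h^n_i-h^n_j\to+\infty$, and $j\approx i$ if the limit is finite. The classes of $\approx$ are totally ordered by $\prec$. Let $I$ be the top class. Put
$$m_i(h)=\sum_{j\prec i}(h_i-h_j)+\sum_{j\approx i}(h_i-h_j)^+.$$
The limit of $\mu_i(h^n+h)-\mu_i(h^n)$ is $m_i(h)+O(1)$, uniformly in $h$. Also, $\mu_i(h^n)-\chi_i(h^n)=\sum_j(h_j^n-h_i^n)^+$ has a finite limit if $i\in I$, and tends to $+\infty$ otherwise.

Call $i\in I$ *near* if $\zeta_i\ne\infty$, and *far* otherwise. By (3) and (6), $b$ is at bounded distance from $b_0=\sum_ib_i$, where:

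- if $i$ is near, $b_i=\max(m_i,\,2\ell_i(z_i-\zeta_i)-m_i)$;
- if $i$ is far, $b_i=-m_i$;
- if $i\notin I$, then $b_i$ is $-m_i$, $|m_i|$ or $m_i$, according as $\lim(\ell_i(v_n)-\mu_i(h^n))$ is $+\infty$, finite or $-\infty$.

Since $\sum_i|m_i(h)-m_i(h')|\le\|h-h'\|$, the function $b_0$ is $1$-Lipschitz in $h$. We also use the following observation.

$(*)$ Suppose $J\subseteq I$ and $h_i=\max_{j\in I}h_j$ for all $i\in J$. Then $m_i(h)=\chi_i(h)$ for $i\in J$. Raising the coordinates in $J$ together increases these $m_i$ at rate $d-|J|$ and changes no other $m_j$.

**A preliminary route.** Start at any point $(z,h)$. Let $J$ be the set of $i\in I$ at which $h_i$ is maximal. If $J$ contains a far index, stop. Otherwise do the following for each $i\in J$ in turn:

1. raise $h_i$, if necessary, until $\chi_i(h)\ge\ell_i(z_i-\zeta_i)$;
2. jump to $z_i=\zeta_i$;
3. lower $h_i$ to its previous value.

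If $J=I$, stop. If not, lower the coordinates in $J$ together until $J$ grows, and repeat.

By $(*)$, the function $b_0$ never increases along this route. At the end, either $J$ contains a far index, or all indices in $I$ are near and $z_i=\zeta_i$ for all $i\in I$. Apply this procedure to two given points of $\{b_0\le-M\}$, and call the results $(z,h)$ and $(z',h')$.

**Suppose there is no far index.** If $I=\Sigma$, then $b_0\ge0$ and there is nothing to prove. Otherwise slide both points by $-s\sum_{i\in I}e_i$. As $s$ grows, $b_0$ decreases linearly, and $\chi_j$ increases linearly for every $j\notin I$. For large $s$ we can jump from $z_j$ to $z_j'$ for all $j\notin I$, without changing $b_0$. A slide by $h'-h$ then joins the two points, and for large $s$ it stays in $\{b_0\le-M\}$.

**Suppose there is a far index.** Let $t$ and $t'$ be far indices at which $h$ and $h'$, respectively, are maximal on $I$. By $(*)$, $b_0$ decreases linearly along the rays $(z,h+se_t)$ and $(z',h'+se_{t'})$. So it suffices to join $(z,se_t)$ to $(z',se_{t'})$ by routes on which the maximum of $b_0$ tends to $-\infty$ as $s\to\infty$.

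For $c,c'\ge0$, all the $m_j$ other than $m_t,m_{t'}$ vanish at $ce_t+c'e_{t'}$. Thus for every $\tilde z\in E$,
$$b_0(\tilde z,ce_t+c'e_{t'})=b_0(\tilde z,0)-\|ce_t+c'e_{t'}\|\le b_0(\tilde z,0)-(d-2)(c+c').$$
Since $d\ge3$, we may slide from $(z,se_t)$ to $(z,se_{t'})$.

Now change the coordinates of $z$ one at a time. To change $z_i$, slide to $se_{t'}+\frac34se_i$. There
$$\chi_i\ge\bigl(\tfrac34(d-1)-1\bigr)s\ge s/2,$$
so for large $s$ we can jump to $z_i'$. Then slide back. By the Lipschitz bound, $b_0\le-\frac14(d-1)s+O(1)$ throughout. This completes case (I).

### Case (II)

Here we take $b_0=b$. Write $h^n=(y^n,x^n)$ and $\sigma_j=-\lim y_j^n\in[-\infty,\infty]$. By (4) and (6),
$$b=\sum_{j=1}^kb_j(z_j,y_j)+\psi,$$
where $\psi$ is the contribution of $\|x\|+2\Theta^+$ plus a constant. Each $b_j$ has one of two forms:

- *type 1:* $b_j=-y_j$, if $\zeta_j=\infty$ or $\sigma_j=+\infty$;
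- *type 2:* $b_j=2\max(\ell_j(z_j-\zeta_j),y_j,\sigma_j)-y_j$, otherwise.

The function $\psi$ does not involve the $z_j$ at finite places. As a function of $y_j$, it is constant on the range $y_j\ge\sigma_j$.

Let $X_j=K_j\times\mathbb R$ be the space of pairs $(z_j,y_j)$. Since $\chi_j=y_j$, routes in $X_j$ make sense independently of the other coordinates. Define *descent* in $X_j$ as follows.

- In type 1, raise $y_j$.
- In type 2, raise $y_j$ to $\ell_j(z_j-\zeta_j)$ if it is smaller, jump to $z_j=\zeta_j$, and slide $y_j$ towards $\sigma_j$.

Descent never increases $b_j$. Any two points of $X_j$ can be brought to a common point by descent, followed in type 1 by one jump that does not change $b_j$.

We now join two points of $\{b\le-M\}$. There are three cases.

**(a) Some $\sigma_j=-\infty$.** Then $b-b_j$ is independent of the $X_j$-coordinate, and $b_j\to-\infty$ under descent. Fix a route joining the remaining coordinates of the two points, using slides at the archimedean places. The function $b-b_j$ is bounded on this route. Bring the two $X_j$-coordinates to a common point at which $b_j$ is sufficiently negative, and then follow the fixed route.

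**(b) Some coordinate of $x^n$ tends to $\pm\infty$.** Let $f$ be the corresponding basis vector of $W$, with the opposite sign. By Lemma 4, sliding in direction $f$ decreases $b$ at rate at least $3/5$. Slide both points by $sf$.

Fix a route between the original points that first slides the archimedean $z_i$ to their final values and then leaves them fixed. Its translate by $sf$ is still a route, since $\chi_j(f)=0$ at finite places.

On the first part of the translated route, $b$ differs from its initial value by at most $s/10+O(1)$. This follows from the improved form of (5), because $|\chi_i(f)|\le1/20$. On the rest, $b$ changes by $O(1)$. So $b\le-s/2+O(1)$ along the translated route, and a large $s$ suffices.

**(c) The sequence $x^n$ has a finite limit $x^\infty$, and all $\sigma_j>-\infty$.** In both points, slide $x$ straight to $-x^\infty$. By Lemma 4 this does not increase $b$. Keep $x=-x^\infty$ from now on.

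Since $x^n+x\to0$, Lemma 4 lets us compute the limit using the value of $\Theta$ at $W$-coordinate $0$. There the only geodesic is constant, and it has $R_i=0$. By (6), that value is
$$\Theta_n=\max_{i\text{ arch.}}\Bigl(\ell_i(z_i-\zeta^n)+\chi_i(x^n)+\sum_jw_{ij}\min(y_j,-y_j^n)\Bigr).$$
The last two summands have finite limits.

Suppose first that every archimedean $\zeta_i$ is finite. Slide each archimedean $z_i$ straight to $\zeta_i$. This does not increase $\psi$. Afterwards $\Theta_n\to-\infty$ for every $y$, so $\psi$ is constant in $y$. Bringing the coordinates together in each $X_j$ now joins the two points.

Suppose instead that some archimedean $\zeta_i=\infty$. Then $\Theta_n\to+\infty$, and
$$\psi=2\max_{i\text{ arch.}}\Bigl(c_i+\sum_jw_{ij}\min(y_j,\sigma_j)\Bigr)$$
for constants $c_i\in[-\infty,\infty)$, not all $-\infty$. The archimedean $z_i$ no longer appear, so they can be moved freely. Regard $b$ as a function on $X_1\times\dots\times X_k$.

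From every point of $X_j$ there is an *escape*: a route, continued indefinitely, along which $b$ is nonincreasing and tends to $-\infty$, whatever the other coordinates are.

- If $y_j\le\sigma_j$, lower $y_j$. Then $b_j$ increases at rate $1$, while $\psi$ decreases at rate at least $4/3$.
- If $y_j>\sigma_j$, use descent. It stays in the range $y_j\ge\sigma_j$, so $\psi$ is unchanged. In type 1 this is already an escape. In type 2 it reaches $y_j=\sigma_j$, and we continue by lowering $y_j$.

Put $Y=X_2\times\dots\times X_k$. Since $k\ge2$, both $X_1$ and $Y$ have escapes. Along a fixed route in either factor, the oscillation of $b$ is bounded independently of the other coordinate.

Let the two points be $(p,q)$ and $(p',q')$ in $X_1\times Y$. Choose a route $\gamma$ from $p$ to $p'$. Escape from $q'$ to a point $q''$ so far that $b\le-M$ on $\gamma\times\{q''\}$. Choose a route $\gamma'$ from $q$ to $q''$. Escape from $p$ to a point $p''$ so far that $b\le-M$ on $\{p''\}\times\gamma'$. Then
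$$(p,q)\to(p'',q)\to(p'',q'')\to(p,q'')\to(p',q'')\to(p',q')$$
is a route in $\{b\le-M\}$. Indeed, the second and fourth legs lie there by construction. Each of the other three is part of an escape from a point of that set, traversed forwards or backwards.

This proves Proposition 6, and hence Theorem C. ∎

## 7. Proof of Corollary D

(1) Let $K$ be the splitting field of $x^3-x-1$, with roots $\theta_1,\theta_2,\theta_3$. These roots are units, and their product is $1$. The polynomial has discriminant $-23$, so $K$ has degree six and three places at infinity, all complex. Let $\Sigma$ consist of these places.

At the $i$-th place, $\theta_i$ becomes the real root $\theta>1$, and the other two roots have modulus $\theta^{-1/2}$. The logarithmic vectors of $\theta_1$ and $\theta_2$ are therefore
$$\tfrac12\log\theta\cdot(2,-1,-1)\qquad\text{and}\qquad\tfrac12\log\theta\cdot(-1,2,-1).$$
So $Q=\langle\theta_1,\theta_2\rangle\cong\mathbb Z^2$ has finite index in $\mathcal O^\times$ and satisfies (I). By Theorem C, the torsion-free polycyclic group $\Gamma\cong\mathbb Z^6\rtimes\mathbb Z^2$ is almost convex for some generating set.

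Since $\theta_1$ acts on $\mathbb Z^6$ with an eigenvalue $\theta>1$, the group is not virtually nilpotent. It has exponential growth by the Milnor–Wolf theorem.

(2) If $|\Sigma|=2$, the actions of $\Gamma$ on the two completions have opposite nonzero weights, so Theorem A applies with $A=\mathcal O$. If $|\Sigma|\ge3$, function fields satisfy (I), and the other listed fields satisfy (II).

(3) The substitution $x\mapsto1$ maps Baumslag's metabelian group onto $\mathbb Z[1/2]\rtimes\langle2\rangle=BS(1,2)$, so Corollary B applies. Its reduction modulo $p$ is the group $\Gamma$ for $K=\mathbb F_p(x)$, $\Sigma=\{0,-1,\infty\}$ and $Q=\langle x,1+x\rangle$, so part (2) applies. ∎

## References

- [Ba] A. Balitskiy, *Equality cases in Viterbo's conjecture and isoperimetric billiard inequalities*, arXiv:1512.01657.
- [Bg] C. Bregman, *Rational growth and almost convexity of higher-dimensional torus bundles*, arXiv:1503.06820.
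- [Br] E. Breuillard, *On uniform exponential growth for solvable groups*, arXiv:math/0602076.
- [C] J. W. Cannon, *Almost convex groups*, Geom. Dedicata 22 (1987), 197–210.
- [CFGT] J. W. Cannon, W. J. Floyd, M. A. Grayson and W. P. Thurston, *Solvgroups are not almost convex*, Geom. Dedicata 31 (1989).
- [EH] M. Elder and S. Hermiller, *Minimal almost convexity*, J. Group Theory 8 (2005), 239–266.
- [L] D. N. Levitin, *Left-invariant Riemannian distances on higher-rank Sol-type groups*, arXiv:2412.11290.
- [MS] C. F. Miller III and M. Shapiro, *Solvable Baumslag–Solitar groups are not almost convex*, arXiv:math/9702202.
- [ORS] Y. Ostrover, V. G. B. Ramos and D. Sepe, *From Lagrangian products to toric domains via the Toda lattice*, arXiv:2309.10912.
- [S] V. Salo, *Examples of non-Busemann horoballs*, note, 2020.
- [SS] M. Shapiro and M. Stein, *Almost convex groups and the eight geometries*, Geom. Dedicata 55 (1995), 125–140.
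- [W1] A. D. Warshall, *Strongly $t$-logarithmic $t$-generating sets: geometric properties of some soluble groups*, arXiv:0808.2789.
- [W2] A. D. Warshall, *Pairs of valuations and the geometry of soluble groups*, arXiv:0907.5579.
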